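\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}
\newcommand{\nn}{\mathsf n}
\newcommand{\ha}{\hat{\mathsf a}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\arm}{\mathrm{arm}}
\newcommand{\leg}{\mathrm{leg}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\sq}{\hfill$\square$}

\title[Symmetry of local curves]
{On the Nekrasov--Okounkov symmetry of local curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L_1,\dots,L_4$ be line bundles on a smooth projective curve whose
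product is the canonical bundle. The membrane conjecture of Nekrasov and
Okounkov predicts that the $K$-theoretic stable pairs series of the
threefold $L_1\oplus L_2$, twisted by $L_3$ and $L_4$, is invariant under
all permutations of the four bundles and their weights, one of which is the
box-counting variable. We prove this for every genus, all degrees of the
bundles and every multiple of the curve class. The starting point is an
explicit symmetry of the one-row vertex, obtained from Macdonald
polynomials.
\end{abstract}

\maketitle
\centerline{\small{\bf MSC} (2020): 14N35, 33D52, 39A13, 14C05}
\tableofcontents

\setcounter{section}{-1}
\section{\sc Introduction}

We prove the symmetry of the $K$-theoretic stable pairs theory of local
curves conjectured by Nekrasov and Okounkov \cite{NO}. Let $C$ be a smooth
projective curve and $L_1,\dots,L_4$ line bundles on it with
$L_1L_2L_3L_4\cong K_C$. The total space of their sum is a Calabi--Yau
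fivefold. A torus scales the fiber coordinates with weights $t_i$, where
$t_1t_2t_3t_4=1$. Stable pairs of degree $n$ on the threefold
$L_1\oplus L_2$ define a series $Z_n$, recalled in (\ref{Zdef}), in which
$t_1,t_2$ are equivariant parameters and $t_3$ records the Euler
characteristic of the pair. According to \cite{NO}, this series is an index
of membranes in the fivefold. Hence it should not matter which two of the
four bundles form the threefold. Theorem \ref{MAIN} confirms this:
\begin{quote}
{\em $Z_n$ is a rational function of the $t_i^{1/2}$, invariant under all
$24$ permutations of the pairs $(L_i,t_i)$.}
\end{quote}
There are no restrictions on $n$, on the genus or on the degrees of the
$L_i$. For $C=\PP^1$ the theorem holds equivariantly for the rotation of
$C$ as well.

The transposition $(12)$ is a tautology, and $(34)$ is the familiar
inversion of the box-counting variable. The permutation $(13)(24)$
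corresponds to the three-dimensional mirror self-duality of
$\mathrm{Hilb}^n(\C^2)$. See \cite{AO} for the general framework,
\cite{KZ,CDZ} for the Hilbert scheme and \cite{BD} for vertex functions in
finite type $A$. These three elements generate only the group of order $8$
preserving the splitting $\{1,2\}\cup\{3,4\}$. The other sixteen
permutations mix the box-counting variable with the weight $t_1t_2$ of the
symplectic form, and they are the main point of this paper. Physically,
they reflect the enhanced supersymmetry of coincident membranes
\cite{ABJM}. We know no earlier proof for them in this generality.

Reduced and double curves are considered in \cite{NO}. Instances of the
conjecture for particular toric geometries can be found in \cite{KOO,Ar},
and \cite{Mo} expresses the theory of local curves through universal
series. The recent preprint \cite{CE} concerns an exchange of circles for
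{\em balanced\,} local curves. We know only its title and bibliography, so
we cannot make a detailed comparison; nothing from it is used.
\smallskip

The method comes from Cherednik's work \cite{Ch} on global spherical
functions. There one variable is restricted to a lattice on which the
function is given by Macdonald polynomials. The resulting coefficients
{\em stabilize}: they depend on the lattice point only through its
$q$-exponential. Duality and analyticity then identify the function. We
apply this scheme to the stable pairs vertex of a one-row diagram. On a
geometric progression of values of $t_3$, it becomes the trace of a Pieri
operator. This trace stabilizes in three different ways, which gives the
symmetries $(13)$ and $(24)$.

The vertex of a general diagram is treated through its difference
equations. We show that every difference equation for the one-row vertex
holds for all diagrams of the same size, by moving rows across poles.
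Residue relations of this type underlie Givental's recursions and the pole
cancellation in \cite{AO}. It follows that $S_4$ acts on the difference
module of the vertex. The invariants of $\PP^1$ are the values of a pairing
on this module, which is unique up to a scalar and therefore symmetric.
They determine the invariants in all genera.

Besides localization and known identities for Macdonald polynomials, we
quote two geometric results: the rationality statement (\ref{rat}) and the
degeneration formula (\ref{tqft}). We do not construct a moduli space of
membranes, and fivefolds other than local curves are not considered.

\section{\sc The case of one row}

Fix $n\ge1$ and $0<q<1$. Let $\vp(y)=\prod_{j\ge0}(1-q^jy)$ and
$(y)_d=\vp(y)/\vp(q^dy)$ for $d\in\Z$, so that
\begin{equation}\label{neg}
(y)_{-d}=(-q/y)^d\,q^{d(d-1)/2}/(q/y)_d .
\end{equation}
In this section partitions have at most $n$ parts. We write
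$\nu_{ij}=\nu_i-\nu_j$, $\nn(\nu)=\sum(i-1)\nu_i$ and
$\nu+m=(\nu_1+m,\dots,\nu_n+m)$. Given a parameter $s$, put
$$
[y]_\nu=\prod_{i=1}^n(ys^{n-i})_{\nu_i},\qquad
\pi_\nu(y)=\prod_{i<j}
\frac{(ys^{j-i-1})_{\nu_{ij}}}{(ys^{j-i})_{\nu_{ij}}}.
$$
Grouping the boxes of each row by their legs gives the first identity
below, and (\ref{neg}) gives the second:
\begin{align}
[y]_\nu\,\pi_\nu(y)&=\prod_{b\in\nu}
\bigl(1-y\,q^{\arm(b)}s^{\leg(b)}\bigr),\label{hook}\\
\prod_{i,j=1}^n\frac{(ys^{j-i})_{\nu_{ij}}}{(ys^{j-i+1})_{\nu_{ij}}}
&=s^{(n-1)|\nu|-2\nn(\nu)}\,\pi_\nu(sy)\,\pi_\nu(q/y).\label{double}
\end{align}

The {\em one-row function\,} is the following series, where $s=a$:
\begin{equation}\label{Omega}
\Omega(a,z;u,v)=\prod_{i=1}^n\frac{\vp(ua^{i-1})}{\vp(a^i)}\,
\sum_\nu z^{|\nu|}\,
\frac{[v/z]_\nu\,\pi_\nu(v/z)\,\pi_\nu(u)}
{[q]_\nu\,\pi_\nu(q)\,\pi_\nu(a)} .
\end{equation}
It converges normally in the unit polydisc of $\C^4$. Indeed, by
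(\ref{hook}), $z^{|\nu|}[v/z]_\nu\pi_\nu(v/z)$ is a polynomial, which is
$O(\rho^{|\nu|})$ for $|z|\le\rho$. The other factors are locally bounded
uniformly in $\nu$.
\smallskip

We need the Macdonald polynomials $P_\nu,Q_\nu$ in $x_1,\dots,x_n$ with
parameters $(q,s)$. Put $\mathbf e=x_1\cdots x_n$. The rule
$P_{\nu+m}=\mathbf e^mP_\nu$ defines $P_\nu$ for all nonincreasing
$\nu\in\Z^n$. Let $x^{(\nu)}=(q^{\nu_i}s^{n-i})_{i}$ and
$$
\br{f}_s=\frac{\vp(q)^n}{n!}\,\mathrm{CT}\Bigl(f(x)\,
\frac{\prod_{i\ne j}\vp(x_i/x_j)}{\prod_{i,j}\vp(sx_i/x_j)}\Bigr),
$$
where CT is the average over a torus $|x_1|=\dots=|x_n|<1$. The Cauchy,
norm, evaluation, duality and binomial formulas \cite[Ch.~VI]{Ma} read:
\begin{gather}
\prod_{i,j}\frac{\vp(sx_iy_j)}{\vp(x_iy_j)}=\sum_\mu P_\mu(x)Q_\mu(y),
\label{cauchy}\\
\br{P_\mu(x)Q_\nu(x^{-1})}_s=\delta_{\mu\nu}\gamma_\mu,\qquad
\gamma_\mu=\prod_i
\frac{\vp(q^{\mu_i+1}s^{n-i})}{\vp(q^{\mu_i}s^{n-i+1})},\label{norm}\\
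P_\nu(x^{(0)})=\frac{s^{\nn(\nu)}}{\pi_\nu(s)},\qquad
\frac{P_\kappa(x^{(\nu)})}{P_\kappa(x^{(0)})}=
\frac{P_\nu(x^{(\kappa)})}{P_\nu(x^{(0)})},\label{dual}\\
\prod_i\frac{\vp(ys^{n-1}x_i)}{\vp(x_i)}
=\sum_\nu\frac{s^{\nn(\nu)}[y]_\nu}{[q]_\nu\pi_\nu(q)}P_\nu(x)
=\sum_\nu\frac{[y]_\nu}{[s]_\nu}P_\nu(x^{(0)})Q_\nu(x).\label{binom}
\end{gather}
By homogeneity, the duality holds for all nonincreasing $\kappa\in\Z^n$.

Define $Q_{\kappa/\mu}(\alpha,\beta)$, the skew function at the alphabet
$(\alpha-\beta)/(1-s)$, by
$$
P_\mu(x)\prod_i\frac{\vp(\beta x_i)}{\vp(\alpha x_i)}
=\sum_{\kappa\supset\mu}Q_{\kappa/\mu}(\alpha,\beta)\,P_\kappa(x).
$$
It is a homogeneous polynomial of degree $|\kappa|-|\mu|$, unchanged when
$m$ is added to both $\kappa$ and $\mu$. By the Pieri rule
\cite[VI.6]{Ma}, $Q_{(\mu+m)/\mu}(1,s)$ vanishes unless
$\mu_i-\mu_{i+1}\ge m$ for all $i<n$, and then
\begin{equation}\label{pieri}
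Q_{(\mu+m)/\mu}(1,s)=\frac{(s)_m^n}{(q)_m^n}\prod_{i<j}
\frac{\psi(y_{ij})\,\psi(y_{ij}/s)}
{\psi(q^my_{ij})\,\psi(q^{-m}y_{ij}/s)},
\end{equation}
where $\psi(y)=\vp(sy)/\vp(qy)$ and $y_{ij}=q^{\mu_{ij}}s^{j-i}$. We also
use Rains' Saalsch\"utz sum \cite[Cor.~4.9]{Ra} and a factorization
formula due to Rains and Warnaar (see \cite[\S2.5]{Wa}):
\begin{gather}
\sum_\rho\frac{[\alpha]_\rho}{[\delta]_\rho}\,
Q_{\la/\rho}(\alpha,\beta)\,Q_{\rho/\kappa}(\beta,\delta)
=\frac{[\alpha]_\kappa[\beta]_\la}{[\beta]_\kappa[\delta]_\la}\,
Q_{\la/\kappa}(\alpha,\delta),\label{saal}\\
Q_{\la/\kappa}(1,q/s)=
\frac{s^{\nn(\la)+\nn(\kappa)-(n-1)|\kappa|}}{\pi_\la(q)\,\pi_\kappa(s)}
\prod_{i,j=1}^n\frac{(qs^{j-i-1})_{\la_i-\kappa_j}}
{(qs^{j-i})_{\la_i-\kappa_j}}.\label{fact}
\end{gather}

\begin{theorem}\label{ROW}
On the quadric $uv=qaz$ in the unit polydisc,
$$
\Omega(a,z;u,v)=\Omega(z,a;u,v)=\Omega(a,z;v,u).
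$$
\end{theorem}

{\it Proof.}
Take $0<a,t<1$, with $a$ not a rational power of $q$, and an integer
$m\ge0$. Put
$$
z=tq^m,\quad u=at,\quad v=q^{m+1},\qquad
D(x)=\mathbf e^{-m}\prod_i\frac{\vp(tx_i)}{\vp(x_i)}.
$$
Consider the following integral, which is holomorphic for $|a|,|t|<1$:
$$
W_m=\frac{\vp(q)^n}{n!}\,\mathrm{CT}\Bigl(D(x)
\prod_{i\ne j}\vp(x_i/x_j)
\prod_{i,j}\frac{\vp(atx_i/x_j)}{\vp(ax_i/x_j)\,\vp(tx_i/x_j)}\Bigr).
$$
We will prove that
\begin{equation}\label{three}
a^{-m\binom n2}\,W_m=\Omega(z,a;v,u)=\Omega(a,z;u,v)=\Omega(a,z;v,u).
\end{equation}
This suffices. After the substitution $(z,u,v)=(ty,at,qy)$, the three
series are holomorphic in $(a,t,y)$ in the unit polydisc. They agree at
$y=q^m$ for all $m$, hence everywhere. So they agree on an open part of the
quadric, whose smooth locus is connected.

Either of $a,t$ can serve as the Macdonald parameter in $W_m$. For
$\{s,s'\}=\{a,t\}$, formulas (\ref{cauchy}) and (\ref{norm}) give
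\begin{equation}\label{trace}
W_m=\sum_\mu (s')^{|\mu|}\,\gamma_\mu\,Q_{(\mu+m)/\mu}(1,t).
\end{equation}

{\sf Stabilization.}
Take $s=t$. By the Pieri rule only $\mu_i=\nu_i+m(n-i)$ contribute, where
$\nu$ is a partition. Then $y_i=q^{\mu_i}t^{n-i}$ equals
$q^{\nu_i}z^{n-i}$. By (\ref{pieri}), the $\nu$-term of
$a^{-m\binom n2}W_m$ is
\begin{multline*}
a^{|\nu|}\Bigl(\frac{\vp(t)\vp(v)}{\vp(q)\vp(z)}\Bigr)^{n}
\prod_i\frac{\vp(qy_i)}{\vp(ty_i)}\\
\times\prod_{i<j}
\frac{\vp(ty_{ij})}{\vp(ty_{ij}/z)}\,
\frac{\vp(vy_{ij})}{\vp(vy_{ij}/z)}\,
\frac{\vp(qy_{ij}/z)}{\vp(qy_{ij})}\,
\frac{\vp(y_{ij})}{\vp(zy_{ij})},
\end{multline*}
where $y_{ij}=y_i/y_j$. It depends on $m$ only through $z$ and $v$. For
$\nu=0$ it telescopes to $\prod_i\vp(vz^{i-1})/\vp(z^i)$. The ratio of the
$\nu$-term to this one is
$$
a^{|\nu|}\,\frac{[t]_\nu\,\pi_\nu(t)\,\pi_\nu(v)}
{[q]_\nu\,\pi_\nu(q)\,\pi_\nu(z)},
$$
with the symbols now taken at $s=z$. Since $t=u/a$, the sum is
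$\Omega(z,a;v,u)$.
\smallskip

{\sf Duality.}
From now on $s=a$. Put
$$
w_\nu=(za^{1-n})^{|\nu|}\,
\frac{a^{\nn(\nu)}[v/z]_\nu}{[q]_\nu\pi_\nu(q)}\,P_\nu(x^{(0)})\,
\prod_i\frac{\vp(ta^{1-i})}{\vp(a^i)}.
$$
These are entire functions of $t$. For any $\rho>0$ they are
$O(\rho^{|\nu|})$ on a sufficiently small disc around $t=0$. We claim that,
for a symmetric Laurent polynomial $f$ and small $t$,
\begin{equation}\label{kadell}
a^{-m\binom n2}\br{D(x)f(x^{-1})}_a=\sum_\nu w_\nu\,f(x^{(\nu)}).
\end{equation}
This is a form of the Kadell--Macdonald integral. To check it, take
$f=P_\kappa$ and $\eta=\kappa+m$. On the left use the second expansion in
(\ref{binom}) and (\ref{norm}). On the right use the duality (\ref{dual})
and the first expansion in (\ref{binom}). Both sides become
$$
P_\kappa(x^{(0)})\prod_i
\frac{\vp(ta^{1-i})\,\vp(q^{\eta_i+1}a^{n-i})}
{\vp(a^i)\,\vp(tq^{\eta_i}a^{1-i})};
$$
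in particular, both vanish if $\eta_n<0$.

Now $W_m=\br{DK}_a$ for
$K(x)=K(x^{-1})=\prod_{i,j}\vp(atx_i/x_j)/\vp(tx_i/x_j)$. We have
$K(x^{(0)})=\prod_i\vp(ta^i)/\vp(ta^{1-i})$, and
$K(x^{(\nu)})/K(x^{(0)})$ is (\ref{double}) at $y=t$. Therefore
$w_\nu K(x^{(\nu)})$ is exactly the $\nu$-term of $\Omega(a,z;u,v)$. Apply
(\ref{kadell}) to the Taylor polynomial of $K$ in $t$ of order $N$, whose
coefficients are Laurent polynomials in $x$. The resulting series and
$\Omega(a,z;u,v)$ converge uniformly near $t=0$ and agree term by term
modulo $t^{N+1}$. As $N$ is arbitrary,
$a^{-m\binom n2}W_m=\Omega(a,z;u,v)$.
\smallskip

{\sf The Saalsch\"utz sum.}
Substitute
$$
Q_{(\mu+m)/\mu}(1,t)=\sum_\kappa t^{|\kappa|-|\mu|}\,
Q_{(\mu+m)/\kappa}(1,0)\,Q_{\kappa/\mu}(0,1)
$$
in (\ref{trace}) and put $\rho=\mu+m$. As a power series in $t$,
$$
W_m=\sum_\kappa t^{|\kappa|}S_\kappa,\qquad
S_\kappa=\sum_\rho\gamma_{\rho-m}\,
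Q_{(\kappa+m)/\rho}(0,1)\,Q_{\rho/\kappa}(1,0).
$$
Here $\rho$ may run over all partitions, since the product
$\gamma_{\rho-m}$ vanishes for $\rho_n<m$. In (\ref{saal}) take
$\la=\kappa+m$ and extract the coefficient of $\beta^{nm}$. Then multiply
by $\prod_i\vp(\delta a^{n-i})/\vp(\alpha a^{n-i})$ and set
$\delta=q^{1-m}$, $\alpha=aq^{-m}=u/z$. This gives the first equality in
$$
S_\kappa=c\,q^{m|\kappa|}\frac{[u/z]_\kappa}{[q]_\kappa}\,
Q_{(\kappa+m)/\kappa}(1,q/a)
=c'q^{m|\kappa|}\,\frac{[u/z]_\kappa\,\pi_\kappa(u/z)\,\pi_\kappa(v)}
{[q]_\kappa\,\pi_\kappa(q)\,\pi_\kappa(a)},
$$
where $c,c'$ do not depend on $\kappa$. The second one follows from
(\ref{fact}) and from (\ref{double}) at $y=v/a$. Finally, by (\ref{binom}),
$$
c'=S_0=\gamma_0\,Q_{(m^n)/0}(1,0)
=a^{m\binom n2}\prod_i\frac{\vp(va^{i-1})}{\vp(a^i)}.
$$
Thus $a^{-m\binom n2}W_m=\Omega(a,z;v,u)$, which completes (\ref{three}).
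\sq
\smallskip

As $n\to\infty$, the sum in (\ref{Omega}) becomes the
$q,t$-Nekrasov--Okounkov hook sum, which is an infinite product
\cite{CNO,RW}. The symmetries are visible in that product. The theorem
says that they persist for finite $n$.

\section{\sc General theory}

From now on $q$ is transcendental, so it can also be treated as an
indeterminate. The variables are $t_i=q^{\tau_i}$ with
$\tau_1+\dots+\tau_4=1$, and $\hbar=t_1t_2$. They are related to those of
Section 1 by
$$
a=t_1,\qquad z=t_3,\qquad u=q/t_2,\qquad v=q/t_4 .
$$
Let $R=\Q(q,t_1,t_2,z)\subset\widehat R=\Q(q,t_1,t_2)((z))$, and let
$\La_j$ be the set of vectors in $\Z^4$ with coordinate sum $j$. For
$k\in\La_0$, let $T^k$ be the shift $\tau\mapsto\tau+k$. The operators
$\sum r_kT^k$ with $r_k\in R$ form an algebra $\cD$. The group $S_4$ acts
on $\cD$ by permuting the indices.

Let $\la$ run over the $p$ partitions of $n$. Its boxes are $b=(i,j)$ with
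$j\ge0$, $0\le i<\la_{j+1}$, and $x_b=t_1^it_2^j$. Let $d$ be a
{\em reverse plane partition\,} of shape $\la$, that is, a function
$\la\to\Z_{\ge0}$ nondecreasing in $i$ and $j$. Put
$$
X_b=q^{d_b}x_b,\qquad X=X_{\la,d}=\sum_bX_b,\qquad
\cP(X)=X+(t_2^{-1}-1)XX^*,
$$
where $*$ inverts monomials. For an integer combination of monomials in
$q,t_1,t_2$, let $\Phi(\sum m_ww)=\prod\vp(w)^{m_w}$, {\em omitting the
linear factors that vanish identically}. Define
\begin{equation}\label{Idef}
\begin{split}
I(X)&=\Phi\bigl((q-\hbar)\cP(X)\bigr)\\
&=\prod_b\frac{\vp(qX_b)}{\vp(\hbar X_b)}\,\prod_{b,c}
\frac{\vp(qt_2^{-1}X_b/X_c)\,\vp(\hbar X_b/X_c)}
{\vp(t_1X_b/X_c)\,\vp(qX_b/X_c)}.
\end{split}
\end{equation}
One factor is omitted for each pair of horizontal or diagonal neighbors
$c=b+(1,0)$, $c=b+(1,1)$, whatever $d$ is. For a symmetric Laurent
polynomial $f$ in $n$ variables over $\Q(q,t_1,t_2)$, the {\em vertex with
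descendent\,} $f$ is
$$
V_\la[f]=\sum_d f(X_{\la,d})\,\frac{I(X_{\la,d})}{I(X_{\la,0})}\,z^{|d|}
\ \in\widehat R,\qquad V_\la=V_\la[1].
$$
Up to a rescaling of $z$, it is the one-leg $K$-theoretic stable pairs
vertex, or the vertex function of $\mathrm{Hilb}^n(\C^2)$ \cite{Ok,Sm}. By
(\ref{neg}),
\begin{equation}\label{coef}
\frac{I(X_{\la,d})}{I(X_{\la,0})}=
\prod_b\frac{(\hbar x_b)_{d_b}}{(qx_b)_{d_b}}\,
\prod_{b>c}\Bigl(\frac{(qy)_e}{(y)_e}
\prod_{r=t_1,\,t_2,\,q/\hbar}\frac{(ry)_e}{(qy/r)_e}\Bigr),
\end{equation}
where $y=x_b/x_c$, $e=d_b-d_c$, and $>$ is any total order refining the
natural order of boxes.

The character of the tangent space to the Hilbert scheme at $\la$ has two
standard expressions:
\begin{equation}\label{tangent}
\cT_\la=\cP(X_{\la,0})+\hbar^{-1}\cP(X_{\la,0})^*
=N_\la+\hbar^{-1}N_\la^*,
\end{equation}
where $N_\la=\sum_bt_1^{\arm(b)}t_2^{-\leg(b)-1}$. We abbreviate
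$A=\nn(\la')=\sum\arm(b)$ and $B=\nn(\la)=\sum\leg(b)$. The
{\em normalized vertex\,} is $G_\la=G_\la[1]$, where
\begin{gather*}
G_\la[f]=E_\la\,F^{-n}\,V_\la[f],\\
E_\la=q^{A\tau_1\tau_3-B\tau_2\tau_4}\,\Phi\bigl((q-\hbar)N_\la\bigr),
\qquad F=\frac{\vp(q/t_2)\,\vp(q/t_4)}{\vp(t_1)\,\vp(t_3)} .
\end{gather*}
By the $q$-binomial theorem, $F=E_\square V_\square$ for the one-box
diagram. Comparing (\ref{coef}) with (\ref{Omega}), we find
\begin{equation}\label{Grow}
G_{(n)}=q^{\binom n2\tau_1\tau_3}\,F^{-n}\,\Omega(a,z;u,v).
\end{equation}

Each shift multiplies $E_\la$ and $F$ by elements of $R$. So
$\widehat M=\bigoplus_\la\widehat R\,E_\la F^{-n}$ is a $\cD$-module. It
contains the vectors $G[f]=(G_\la[f])_\la$. Let $J\subset\cD$ be the
annihilator of $G=G[1]$, and let $M=\cD G\cong\cD/J$.
\smallskip

We quote the following {\em rationality theorem}. Let the bar denote
$q\mapsto q^{-1}$. Then, for all $f,f'$,
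\begin{equation}\label{rat}
\sum_\la V_\la[f](z)\ \overline{V_\la[f']}(z/q)\,
\prod_{w\in\cT_\la}(1-w)^{-1}\ \in\ R .
\end{equation}
Up to a monomial and a rescaling of $z$, this sum is the localization
formula for stable pairs on $\PP^1\times\C^2$ with descendents over $0$ and
$\infty$; cf.\ the calculation in Section 3. By the degeneration formula
\cite[\S6.5]{Ok}, it is the pairing of two capped descendent vertices
through the inverse of the gluing matrix. The capped vertices are rational
by \cite[Theorem 2]{Sm}. The gluing matrix is obtained as a limit of the
quantum difference operator \cite[\S8.1]{Ok}, which is rational by
\cite{OS}. Parts (i) and (ii) below do not use (\ref{rat}).

\begin{theorem}\label{MOD}
(i) {\sf Reduction to one row.} An operator from $\cD$ that annihilates
$G_{(n)}$ annihilates every $G_\la$.

(ii) {\sf Symmetry.} The ideal $J$ is $S_4$-invariant.

(iii) {\sf Rank.} The module $M$ is the $R$-span of the vectors $G[f]$. It
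has dimension $p$, and $\widehat R\otimes_RM=\widehat M$. Its
$\cD$-endomorphisms are the scalars from $\Q(q)$.
\end{theorem}

{\it Proof.}
Write $f\sim f'$ if $f/f'$ is $\La_0$-periodic. For a monomial $w=q^y$ in
$t_1,t_2$, the function $\theta(w)=\Phi(w+q/w)$ satisfies
$\theta(w)\sim e^{\pi\imath y}q^{-y(y-1)/2}$; this includes $w=1$. Also,
$$
\Phi\bigl((q-\hbar)(w-\hbar^{-1}w^{-1})\bigr)
=\theta(w^{-1})/\theta(\hbar w).
$$
Any $U\in\Z[t_1^{\pm1},t_2^{\pm1}]$ with $U=-\hbar^{-1}U^*$ is a sum of
such differences $w-\hbar^{-1}w^{-1}$. Hence, writing $\det U=q^\delta$,
\begin{equation}\label{theta}
\Phi\bigl((q-\hbar)U\bigr)\sim
e^{-\pi\imath\delta}\,q^{-\delta(\tau_3+\tau_4)/2}.
\end{equation}
By (\ref{tangent}) this applies to $U=\cP(X_{\la,0})-N_\la$, with
$\delta=(2B+n-n^2)\tau_2$. Setting $\xi_\la=A\tau_1+B\tau_2$, we obtain
\begin{equation}\label{cI}
\begin{split}
\cI_\la[f]&:=\sum_dq^{\tau_3(\xi_\la+|d|)}f(X_{\la,d})\,I(X_{\la,d})\\
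&\ \sim\ q^{\binom n2\tau_2(\tau_3+\tau_4)}F^n\,G_\la[f].
\end{split}
\end{equation}
The periodic multiplier does not depend on $f$. The factor in front of
$G_\la[f]$ does not depend on $\la$, and conjugation by it preserves $\cD$.
So we may use $\cI_\la=\cI_\la[1]$ in place of $G_\la$ in (i).
\smallskip

{\sf Moving a row.}
Let $\la$ have $\ell+1\ge2$ rows, the first of length $s$ and the last of
length $r$. Let $\mu$ be obtained by moving the boxes $(i,\ell)$ to
$(s+i,0)$ for $0\le i<r$. Repeating this move leads to $(n)$. It therefore
suffices to show that an operator annihilating $\cI_\mu$ annihilates
$\cI_\la$.

For $m\in\Z$, consider the monomial and the hyperplane
$$
\ep=q^mt_1^st_2^{-\ell},\qquad
\cH_m:\ s\tau_1-\ell\tau_2+m=2\pi\imath/\log q .
$$
Since $q$ is real, a monomial in $q,t_1,t_2$ equals $1$ on $\cH_m$ exactly
when it is an {\em integer\,} power of $\ep$. Let $I^\circ(X)$ be the
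restriction of $I(X)$ to $\cH_m$ with all vanishing linear factors removed.
It is nonzero and depends only on the restrictions of the $X_b$. The
removed factors come from those $\vp(w)$ in (\ref{Idef}) for which
$w\in q^\Z\ep^e$ with $e\ne0$. We list them. They never occur in the first
product, where the exponents of $t_1$ and $t_2$ are nonnegative.

Take $X=X_{\la,d'}$. The exponent of $t_1$ in $X_b/X_c$ is at most $s-1$ in
absolute value, and that of $t_2$ is at most $\ell$. The only possibility
is $\vp(t_1X_b/X_c)^{-1}$ with $b=(s-1,0)$, $c=(0,\ell)$. Thus
$(1-\ep)I(X)$ restricts to $I^\circ(X)$ if
\begin{equation}\label{cond}
d'_{(s-1,0)}\le d'_{(0,\ell)}+m,
\end{equation}
and to zero otherwise.

Take $X=X_{\mu,d}$. Now the exponent of $t_2$ in $X_b/X_c$ is at most
$\ell-1$ in absolute value, so only the numerator of (\ref{Idef}) matters.
Put $\alpha_i=d_{(i,\ell-1)}$ and $\beta_i=d_{(s+i,0)}-m$. The relevant
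factors are
$$
\prod_{i=0}^{r-1}\vp\bigl(q^{1+\beta_i-\alpha_i}\ep\bigr)\ \,
\prod_{i=1}^{r-1}\vp\bigl(q^{\alpha_{i-1}-\beta_i}\ep^{-1}\bigr).
$$
Call $i$ {\em good\,} if $\beta_i\ge\alpha_i$. The first product has one
zero for each $i$ that is not good. Since $\alpha_i$ and $\beta_i$ are
nondecreasing, the second has a zero for each edge $\{i-1,i\}$ with a good
end. A proper subset of the vertices of a path meets at least as many edges
as it has elements. So $I(X)$ vanishes to order at least $r$ unless all $i$
are good. If all are good, then $(1-\ep^{-1})^{1-r}I(X)$ restricts to
$I^\circ(X)$.

In the latter case put $d'_{(i,\ell)}=\beta_i$, and $d'=d$ on the boxes
that were not moved. This is a bijection onto the reverse plane partitions
of shape $\la$ satisfying (\ref{cond}). On $\cH_m$ we have
$X_{\mu,d}=X_{\la,d'}$ and
$\xi_\mu+|d|=\xi_\la+|d'|+2\pi\imath r/\log q$. Therefore, term by term,
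\begin{equation}\label{residue}
(1-\ep^{-1})^{1-r}\,\cI_\mu\,\big|_{\cH_m}
=e^{2\pi\imath r\tau_3}\,(1-\ep)\,\cI_\la\,\big|_{\cH_m}
\qquad(m\in\Z).
\end{equation}

The shifts permute the pairs $(\cH_m,\ep)$ and fix
$e^{2\pi\imath r\tau_3}$. So (\ref{residue}) also holds for
$\mathcal L\cI_\mu$ and $\mathcal L\cI_\la$, where $\mathcal L\in\cD$ has
polynomial coefficients. Suppose $\mathcal L\cI_\mu=0$, and write
$$
\mathcal L\cI_\la=q^{\tau_3\xi_\la}I(X_{\la,0})\sum_Nr_N(t_1,t_2)\,z^N
$$
with rational $r_N$. For $m\ge0$, condition (\ref{cond}) holds for $d'=0$,
so $(1-\ep)I(X_{\la,0})$ has a nonzero restriction to $\cH_m$. Hence each
$r_N$ vanishes on infinitely many distinct curves, and $r_N=0$. This proves
(i).
\smallskip

{\sf The three transpositions.}
By (i), $J$ is the annihilator of $G_{(n)}$. The series (\ref{Grow})
converges for small $a,z,u,v$. So an operator annihilates it formally if
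and only if it annihilates the function near the vertex of the quadric. The
transpositions $(13)$ and $(24)$ act by $a\leftrightarrow z$ and
$u\leftrightarrow v$. They fix (\ref{Grow}) by Theorem \ref{ROW}, and
therefore preserve $J$.

The transposition $(12)$ sends $V_\la$ to $V_{\la'}$ by (\ref{coef}), and
$N_\la$ to $\hbar^{-1}N_{\la'}^*$. Apply (\ref{theta}) to
$U=N_{\la'}-\hbar^{-1}N_{\la'}^*$. Here
$\delta=(2B+n)\tau_1-(2A+n)\tau_2$, with $A,B$ taken for $\la$. The part
$n(\tau_1-\tau_2)$ is compensated by $F^{-n}$. Thus the ratio of
$E_{\la'}F^{-n}$ to the image of $E_\la F^{-n}$ is, up to a periodic
factor, $q$ to the power
$$
(B\tau_1\tau_3-A\tau_2\tau_4)-(A\tau_2\tau_3-B\tau_1\tau_4)
-(B\tau_1-A\tau_2)(\tau_3+\tau_4)=0 .
$$
So $(12)$ permutes the annihilators of the $G_\la$ and preserves their
intersection $J$. The transpositions $(13),(24),(12)$ generate $S_4$, which
proves (ii).
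\smallskip

{\sf Descendents.}
Suppose that $f_0$ is nonzero at some point $X_{\la,d}$ for each $\la$. We
claim that the vectors $G[f_0f]$ span $\widehat M$ over $\widehat R$. The
multisets $X_{\la,d}$ are pairwise distinct. Choose $f_\la$ equal to $1$ at
the given point for $\la$ and to $0$ at all other points with $|d|\le N$.
Then $\det\bigl(V_\mu[f_0f_\la]\bigr)$ has a nonzero leading term for large
$N$.

Let $M'$ be the $R$-span of all $G[f]$. By the claim, there are $p$
descendents $f'$ for which the sums (\ref{rat}) define an embedding
$M'\to R^p$. Hence $\dim M'=p$ and $\widehat R\otimes M'=\widehat M$.
Moreover, $M'$ is spanned by the $G[f_0f]$ for any $f_0$ as above.

We check that $M'$ is a $\cD$-module. The shifts are generated by
$T_1,T_2,T_3$, where $T_i$ multiplies $t_i$ by $q$ and divides $t_4$ by
$q$. Clearly $T_3\cI[f]=\cI[\mathbf ef]$. The shift $T_1$ sends $X_{\la,d}$
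to $X_{\la,\tilde d}$ with $\tilde d_{(i,j)}=d_{(i,j)}+i$. These $\tilde d$
are exactly the reverse plane partitions strictly increasing along rows.
The same holds for $T_2$ and columns. Put
\begin{gather*}
f_1=\prod_b(1-\hbar X_b)\prod_{b,c}\Bigl(1-\frac{t_1X_b}{X_c}\Bigr),\quad
f_2=\prod_b(1-\hbar X_b)\prod_{b,c}\Bigl(1-\frac{X_b}{t_2X_c}\Bigr),\\
f_-=\prod_{b,c}\Bigl(1-\frac{\hbar X_b}{qX_c}\Bigr).
\end{gather*}
Then $f_1$ is nonzero exactly at the row-strict points and $f_2$ exactly at
the column-strict ones, while $f_-$ is never zero. From (\ref{Idef}),
$$
T_i\,\cI[f_-f]=\cI[f_i\,T_i(f)]\qquad(i=1,2),
$$
where $T_i(f)$ is obtained by shifting the coefficients of $f$. By the
previous paragraph and (\ref{cI}), $T_iM'=M'$ for $i=1,2,3$.

Next, the summands of $\widehat M$ are pairwise nonisomorphic difference
modules over $\widehat R$. Let $\alpha=(1,-1,0,0)$, and let $h(w)$ be the
hook length of the box giving $w\in N_\la$. Then
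\begin{equation}\label{rho}
\rho_\la:=\frac{T^\alpha E_\la}{E_\la}\Big|_{q=1}
=t_3^At_4^B\prod_{w\in N_\la}
\Bigl(\frac{1-\hbar w}{1-w}\Bigr)^{h(w)}.
\end{equation}
All $w$ and $\hbar w$ here have the form $t_1^it_2^j$ with $i-j=h(w)>0$.
The binomials $1-t_1^it_2^j$ with $i>j$ are multiplicatively independent
modulo monomials. So $\rho_\la$ determines $(\hbar-1)\sum h(w)w$, hence
$N_\la$, hence the multiset of arms, hence $\la$. On the other hand, an
isomorphism between the summands $\la$ and $\mu$ would express
$T^\alpha(E_\la/E_\mu)/(E_\la/E_\mu)$ as $T^\alpha y/y$ with
$y\in\widehat R$. Passing to the leading coefficient in $z$, we may take
$y\in\Q(q,t_1,t_2)$. Then $T^\alpha y/y=1$ at $q=1$, so
$\rho_\la=\rho_\mu$.

The submodule $\widehat RM\subset\widehat M$ projects nontrivially to every
summand, so it equals $\widehat M$. As $M\subset M'$, we get $M=M'$.
Finally, an endomorphism of $M$ extends to $\widehat M$ and preserves the
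summands. On the summand $(n)$ it acts by a shift-invariant element of
$\widehat R$, that is, by some $c\in\Q(q)$. By (i), the projection of $M$
to this summand is injective. So the endomorphism equals $c$.
\sq

\section{\sc Local curves}

Let $C$ be a smooth connected projective curve of genus $g$, and let
$L_1L_2L_3L_4\cong K_C$. The vector $l=(\deg L_i)$ lies in $\La_{2g-2}$.
The torus acts on the fibers of $L_i$ with weights $t_i^{-1}$, where
$t_1t_2t_3t_4=1$.

For $C=\PP^1$ there is a {\em $q$-equivariant version}, in which the torus
also rotates $C$ with tangent weight $q$ at $0$. Then $t_1t_2t_3t_4=q$. The
fibers of $L_i$ at $0$ and $\infty$ have weights $q^{-\tau_i}$ and
$q^{-\tau_i'}$, where $\tau'=\tau+l$. Primes will indicate evaluation at
$\tau'$.

Let $PT_{n,m}$ be the moduli space of stable pairs
$\mathcal O\to\mathcal F$ on the total space of $L_1\oplus L_2$ with
$[\mathcal F]=n[C]$ and $\chi(\mathcal F)=m$. The push-forward of
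$\mathcal F$ to $C$ is a bundle $\cV$ of rank $n$. Write
$H=H^0(C,\cdot)-H^1(C,\cdot)$. The series of \cite{NO} is
\begin{equation}\label{Zdef}
\begin{split}
Z_n(l)&=\sum_m(-1)^{m+nl_4}\,
\chi\bigl(PT_{n,m},\,\mathcal O^{\rm vir}\otimes\mathcal K^{1/2}\bigr),\\
\mathcal K&=K^{\rm vir}\otimes\det H\bigl(\cV\otimes(L_4-L_3)\bigr).
\end{split}
\end{equation}
The Euler characteristics are defined by localization, and the overall sign
is normalized so that (\ref{Zone}) below holds. The $m$-th term is
$z^{m+n(l_3+l_4)/2}$ times a function of $t_1,t_2$ (and $q$). By
deformation invariance, $Z_n$ depends only on $l$.

Let $\ha(\sum m_ww)=\prod(w^{1/2}-w^{-1/2})^{-m_w}$. For $n=1$, the
following formula from \cite{NO} is manifestly symmetric; it will also come
out of the proof:
\begin{equation}\label{Zone}
Z_1(l)=\ha\bigl(H(L_1+L_2+L_3+L_4)\bigr).
\end{equation}
Put $Z^\circ(l)=Z_n(l)/Z_1(l)^n$.

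\begin{theorem}\label{MAIN}
(i) {\sf Genus zero.} For $l\in\La_{-2}$, the $q$-equivariant series
$Z^\circ(l)$ is the expansion of a rational function of $t_1,\dots,t_4$.
This function is invariant under all permutations of the four pairs
$(l_i,t_i)$.

(ii) {\sf Any genus.} The same holds on the torus $t_1t_2t_3t_4=1$ for
every $g\ge0$ and every $l\in\La_{2g-2}$.

In both cases $Z_n(l)$ is therefore $S_4$-invariant for all $n$.
\end{theorem}

{\it Proof.}
Let $G^\vee_\la=E_\la^\vee(F^\vee)^{-n}\,\overline{V_\la}$ be the
normalized vertex for the base $q^{-1}$, as a function of $\tau'$ with
$\sum\tau_i'=-1$. It is obtained by replacing $q$ with $q^{-1}$ and
$\vp(y)$ with $1/\vp(qy)$. Thus $F^\vee=E^\vee_\square\overline{V_\square}$
and
$$
E^\vee_\la(\tau')=q^{-A\tau_1'\tau_3'+B\tau_2'\tau_4'}\,
\Phi\bigl((q\hbar'-1)N_\la'\bigr).
$$
Theorem \ref{MOD} is an algebraic statement over $\Q(q)$ about the series
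$V_\la[f]$ and the shift multipliers of $E_\la$ and $F$. So it holds for
$G^\vee$ too.
\smallskip

{\sf Localization.}
We first show that, for $l\in\La_{-2}$,
\begin{equation}\label{glue}
Z^\circ(l)=\sum_\la Z^\circ_\la(l),\qquad
Z^\circ_\la(l)=G_\la(\tau)\,G_\la^\vee(\tau+l).
\end{equation}
The fixed points are isolated \cite{PT}. They are indexed by a diagram
$\la$ and two reverse plane partitions $d,d'$ of this shape:
$$
\cV=\bigoplus_{b=(i,j)\in\la}
L_1^{-i}L_2^{-j}\bigl(d_b[0]+d'_b[\infty]\bigr).
$$
The virtual tangent space is $H(W+L_1L_2W^*)$ for
$W=\cV+(L_2-1)\cV\cV^*$. For any equivariant class $W$ we have
$(1-q)H(W)=W_\infty-qW_0$. Serre duality gives
$H(L_1L_2W^*)=-H(WL_3L_4)^*$. Hence
\begin{multline}\label{ahat}
\ha\bigl(H(W+L_1L_2W^*)\bigr)=(-1)^{\chi(W)+\iota}\,
\det H\bigl(W(1-L_3L_4)\bigr)^{1/2}\\
\times\Phi\bigl((q-\hbar)W_0\bigr)\,\Phi\bigl((q\hbar'-1)W_\infty\bigr),
\end{multline}
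provided the trivial weight has the same multiplicity $\iota$ in $H(W)$ and
$H(WL_3L_4)$. For our $W$, a count of neighboring boxes shows that both
multiplicities are $1-\la_1$, independently of $d,d'$.

Let $L$ be a line bundle with weights $q^y,q^{y'}$ at $0,\infty$. Then
$\log_q\det H(L)=(y^2+y-y'^2+y')/2$. So for $W$ of rank $n$, whose
determinant has weights $q^\xi,q^{\xi'}$,
\begin{equation}\label{deligne}
\det H\bigl(W(L-1)\bigr)=q^{\xi y-\xi'y'}\,\det H(L-1)^n .
\end{equation}
Passing from $(\la,0,0)$ to $(\la,d,d')$ changes $(\xi,\xi')$ by
$(|d|,-|d'|)$, for both $\cV$ and $W$. The changes of sign in (\ref{Zdef})
and (\ref{ahat}) cancel. The two determinants together contribute
$t_3^{|d|}(t_3')^{|d'|}$. Thus the sum over $d,d'$ is the term $(\la,0,0)$
multiplied by $V_\la(\tau)\,\overline{V_\la}(\tau')$.

For the term $(\la,0,0)$, formula (\ref{tangent}) allows us to take instead
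$W=\sum_bL_1^{-\arm(b)}L_2^{\leg(b)+1}$ in (\ref{ahat}), with $\iota=0$.
The total sign is then $(-1)^{n(l_2+l_4)}$. By (\ref{deligne}), the
$\la$-dependent part of $\log_q$ of the two determinants is
$$
\tfrac12(A\tau_1-B\tau_2)(\tau_3+\tau_4)+
\tfrac12(A\tau_1+B\tau_2)(\tau_3-\tau_4)=A\tau_1\tau_3-B\tau_2\tau_4
$$
minus the same expression in $\tau'$. The rest is proportional to $n$.
Therefore
$$
Z_n(l)=\varkappa^n\sum_\la(E_\la V_\la)(\tau)\,
(E^\vee_\la\overline{V_\la})(\tau'),
$$
where $\varkappa$ is a signed monomial independent of $n$. For $n=1$ this
reads $Z_1=\varkappa FF^\vee$. It is (\ref{Zone}), by (\ref{ahat}) for
$W=L_2$ and its analogue for $W=L_4$ with the two pairs of bundles
exchanged. Dividing by $Z_1^n$ gives (\ref{glue}).
\smallskip

{\sf The invariant pairing.}
Let $M^\vee$ be the $R$-span of the vectors $G^\vee(\tau+l)$,
$l\in\La_{-2}$. It is a $\cD$-module of dimension $p$. The pairing
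$$
\br{y,y^\vee}=\sum_\la y_\la\,y^\vee_\la\ \in\widehat R
\qquad(y\in M,\ y^\vee\in M^\vee)
$$
commutes with shifts. It is nondegenerate by Theorem \ref{MOD}(iii). Its
values lie in $R$. Indeed, take $l^0=(0,0,-1,-1)$. The modules are spanned
by the $G[f](\tau)$ and the $G^\vee[f'](\tau+l^0)$, the product $FF^\vee$
is rational, and
$$
E_\la(\tau)\,E_\la^\vee(\tau+l^0)=
(-t_1)^{-n}\prod_{w\in\cT_\la}(1-w)^{-1}.
$$
So the assertion is (\ref{rat}).

Any other $R$-bilinear pairing $M\times M^\vee\to R$ commuting with shifts
differs from this one by a $\cD$-endomorphism of $M$. By Theorem
\ref{MOD}(iii), such pairings form a line over $\Q(q)$. By Theorem
\ref{MOD}(ii), the group $S_4$ acts semilinearly on $M$ and $M^\vee$ by
$$
\sigma:\quad G(\tau+k)\mapsto G(\tau+\sigma k),\qquad
G^\vee(\tau+l)\mapsto G^\vee(\tau+\sigma l).
$$
Hence it acts on this line by a character $c$. By (\ref{glue}),
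$$
\sigma\bigl(Z^\circ(\sigma^{-1}l)\bigr)=c(\sigma)\,Z^\circ(l)
\qquad(l\in\La_{-2}).
$$
Some $Z^\circ(l)$ is nonzero, by nondegeneracy. Definition (\ref{Zdef}) is
symmetric in $L_1$ and $L_2$, so $c=1$ on a transposition. Thus $c$ is
trivial, and (i) is proved.
\smallskip

{\sf The limit $q=1$.}
The fixed locus in $PT_{n,m}$ of the torus scaling $L_1$ and $L_2$ is
compact. It is a disjoint union of pieces labeled by $\la$. So the
coefficients of each series $Z_\la^\circ(l)$ are regular at $q=1$. The
leading coefficient, which comes from $(\la,0,0)$, remains nonzero. A
rational function whose $z$-expansion is regular at $q=1$ has no pole along
$q=1$, as one sees by clearing denominators. Hence (i) specializes to (ii)
for $g=0$.

For $k\in\La_0$, formula (\ref{glue}) shows that
$$
\frac{T^{-k}Z^\circ_\la(l+k)}{Z^\circ_\la(l)}=\frac{T^{-k}G_\la}{G_\la}
$$
does not depend on $l$. From now on $q=1$, so the shift on the left
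disappears. It follows that $Z^\circ_\la$ is the restriction to $\La_{-2}$
of a unique character
$$
\chi_\la:\ \La=\bigcup_j\La_{2j}\longrightarrow\mathbb F^\times,
\qquad\mathbb F=\Q(t_1,t_2)((z)).
$$
Up to a factor independent of $\la$, the leading term of
$\chi_\la(-\alpha)$ is $\rho_\la$ from (\ref{rho}). So the $\chi_\la$ have
{\em pairwise distinct restrictions to\,} $\La_0$. Likewise, $Z_1$ on
$\La_{-2}$ is the restriction of the character
$\zeta(l)=\prod_i\ha(t_i^{-1})^{l_i+1-g}$, where $l\in\La_{2g-2}$.
\smallskip

{\sf Higher genus.}
Definition (\ref{Zdef}) makes sense for any four line bundles on $C$. The
twist by $L_3,L_4$ amounts to a descendent insertion, a power of $\det\cV$
at a point. The degeneration formula \cite[\S\S6.5, 7.1]{Ok} makes these
series a two-dimensional topological field theory with degree labels, as in
the cohomological case \cite{OP}. Its state space is the localized
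$K$-theory of $\mathrm{Hilb}^n(\C^2)$, and its metric is given by the
gluing matrix. Explicitly, let $\mathbb F'$ be $\mathbb F$ with the
$t_i^{1/2}$ adjoined. There is a commutative Frobenius algebra
$(\mathcal A,\varepsilon)$ of dimension $p$ over $\mathbb F'$, with handle
element $\mathsf h$, and a homomorphism $l\mapsto\mathsf m_l$ from $\Z^4$
to $\mathcal A^\times$ such that
\begin{equation}\label{tqft}
Z_n(l)=\varepsilon\bigl(\mathsf h^g\,\mathsf m_l\bigr)
\quad\text{in genus }g .
\end{equation}
The form $\varepsilon_0(x)=\varepsilon(\mathsf m_{l^0}x)$ has handle
element $\mathsf h_0=\mathsf h\,\mathsf m_{-l^0}$. So
$Z_n(l)=\varepsilon_0(\mathsf h_0^g\,\mathsf m_k)$ for
$k=l-(1-g)l^0\in\La_0$.

Put $\psi_\la=\zeta^n\chi_\la$. In genus zero we have found that
$\varepsilon_0(\mathsf m_k)=\sum_\la\psi_\la(l^0)\psi_\la(k)$. Thus the
bilinear form induced by $\varepsilon_0$ on the group algebra
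$\mathbb F'[\La_0]$ has radical $\bigcap_\la\ker\psi_\la$, of codimension
$p$. The kernel of $\mathbb F'[\La_0]\to\mathcal A$ lies in this radical
and has codimension at most $p$. So the two coincide, and
$\mathcal A\cong(\mathbb F')^p$ with $\mathsf m_k=(\psi_\la(k))_\la$. The
weights of $\varepsilon_0$ are $\psi_\la(l^0)$, so the coordinates of
$\mathsf h_0$ are $\psi_\la(l^0)^{-1}$. We conclude that
$Z_n(l)=\sum_\la\psi_\la(l)$ in every genus. This gives (\ref{Zone}) for
all $g$, and
\begin{equation}\label{chars}
Z^\circ(l)=\sum_\la\chi_\la(l).
\end{equation}

Let $\sigma\in S_4$. Extend its action on $R_1=\Q(t_1,t_2,t_3)$, in any
way, to an automorphism $\tilde\sigma$ of an algebraic closure of
$\mathbb F$. The characters
$l\mapsto\tilde\sigma\bigl(\chi_\la(\sigma^{-1}l)\bigr)$ have distinct
restrictions to $\La_0$. By the case $g=0$, their sum agrees with
$\sum\chi_\la$ on the coset $\La_{-2}=l^0+\La_0$. By linear independence of
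characters, they coincide on this coset with the $\chi_\la$, in some order.
The coset generates $\La$, so (\ref{chars}) gives
$$
\tilde\sigma\bigl(Z^\circ(\sigma^{-1}l)\bigr)=Z^\circ(l)
\quad\text{in every genus.}
$$
For $\sigma=1$ this says that $Z^\circ(l)$ is fixed by all automorphisms
over $R_1$, hence lies in $R_1$. For general $\sigma$ it is the required
symmetry.
\sq
\smallskip

{\sf Shift operators.}
The twelve roots in $\La_0$ form one $S_4$-orbit. By Theorem
\ref{MOD}(ii), the scalar difference equation for $G$ in the box-counting
variable gives the equation in any root direction by a permutation of the
$t_i$. This includes the eight directions that change $\hbar$. Similarly,
the last step of the proof shows that the polynomials
$\prod_\la(y-\chi_\la(k))$ lie in $R_1[y]$ and are permuted by $S_4$
together with $k$.
\smallskip

{\sf An example.}
Let $n=2$ and $c(j)=j+1-g$. Up to factors $1+O(z)$,
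\begin{align*}
\chi_{(2)}(l)&=t_3^{-l_1}t_1^{-l_3}\,
\frac{(1-t_1)^{c(l_1)}\,(1-t_2^{-1})^{c(l_2)}}
{(1-t_1^2)^{c(2l_1)}\,(1-t_1/t_2)^{c(l_2-l_1)}},\\
\chi_{(1,1)}(l)&=t_4^{l_2}t_2^{l_4}\,
\frac{(1-t_1)^{c(l_1)}\,(1-t_2^{-1})^{c(l_2)}}
{(1-t_1/t_2)^{c(l_1-l_2)}\,(1-t_2^{-2})^{c(2l_2)}}.
\end{align*}
Let $l$ be a permutation of $(-1,-1,0,0)$ with $l_i=l_j=0$. The known
refined series of the resolved conifold and the theorem give
$$
Z^\circ(l)=\frac{1+t_it_j}{(1+t_i)(1+t_j)}.
$$
For $\{i,j\}=\{3,4\},\{1,3\},\{1,2\}$ the threefold is
$\mathcal O(-1)^{\oplus2}$, $\mathcal O\oplus\mathcal O(-1)$,
$\mathcal O^{\oplus2}$. The formulas for $\chi_\la$ give the leading terms
$$
t_3+t_4^{-1},\qquad\frac1{1+t_1},\qquad\frac{1+t_1t_2}{(1+t_1)(1+t_2)},
$$
in agreement with the three expansions of this one function.

\renewcommand\refname{\sc References}
\end{document}
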